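\documentclass{amsart}

\parskip = \medskipamount
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\lap}{\Delta}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\m}{\mathfrak m}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{Multiplicity One for the Half-Volume Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

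\begin{abstract}
We prove that solutions of the Allen-Cahn equation with positive forcing, bounded energy, and bounded index converge with multiplicity one in every dimension $n+1\ge 3$. It follows that each value $\tilde c(p)$ of the half-volume spectrum is the area of a hypersurface of non-zero constant mean curvature enclosing half the volume, unless some minimal hypersurface encloses half the volume. For generic metrics and $3\le n+1\le 8$ the exception does not occur, which proves a conjecture of Mazurowski and Zhou. We also find infinitely many half-volume constant mean curvature hypersurfaces in every closed manifold of dimension at least three with non-negative Ricci curvature or with the Frankel property. In high dimensions the hypersurfaces may have singular sets of codimension seven.
\end{abstract}

\maketitle

\section{Introduction}

The widths $\omega_1\le \omega_2\le \cdots$ of a closed Riemannian manifold $(M^{n+1},g)$ are the min-max values of the area functional over sweepouts with more and more parameters. Gromov \cite{Gr} introduced them as counterparts of the Laplace eigenvalues, and Liokumovich, Marques, and Neves \cite{LMN} proved that they obey a Weyl law. When $3\le n+1\le 7$, each width is the total area of finitely many minimal hypersurfaces counted with multiplicity. If the multiplicities are all one, then different widths come from different hypersurfaces. Zhou \cite{Zh} showed that this is so for generic metrics.

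The widths can also be computed from the Allen-Cahn energy, by work of Gaspar and Guaraco \cite{GG} and Dey \cite{Dey}. Here higher multiplicity means that several transition layers collapse onto the same hypersurface. Chodosh and Mantoulidis \cite{CM} excluded this for generic metrics in dimension three, building on the analysis of layer interactions by Wang and Wei \cite{WW}.

Mazurowski and Zhou \cite{MZ1} added the constraint that each hypersurface enclose half the volume of $M$. This leads to an Almgren-Pitts half-volume spectrum $\tilde\omega_p$ and a phase transition half-volume spectrum $\tilde c(p)$, which Talipov \cite{Ta} has since shown to be equal. The main theorem of \cite{MZ1} says that, for $3\le n+1\le 7$,
\begin{equation}\label{old}
\tilde c(p)=\theta_0\area(\bd\Omega)+\theta_1\area(\Sigma_1)+\dots+\theta_k\area(\Sigma_k).
\end{equation}
Here $\Omega$ has half the volume of $M$, its boundary has constant mean curvature (CMC), the $\Sigma_i$ are minimal, and $\theta_1,\dots,\theta_k$ are even. They conjectured that for a generic metric the $\Sigma_i$ are absent and $\theta_0=1$.

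In a second paper \cite{MZ2}, they developed an Almgren-Pitts theory for this problem. They proved that $\tilde\omega_p$ is the area of a half-volume CMC hypersurface if $3\le n+1\le 5$ and the metric is generic or has positive Ricci curvature. The dimension is limited by the use of diameter bounds for stable CMC hypersurfaces. Jiao and Zhu \cite{JZ} note that dimension six can be added by means of \cite{CHL}, and the recent preprint \cite{Wa} may serve the same purpose in dimension seven. These results do not determine whether the Allen-Cahn solutions behind \eqref{old} produce the extra hypersurfaces $\Sigma_i$.

In this paper, we show that they do not, for any metric and in any dimension, unless $\bd\Omega$ is itself minimal. We use the following terminology. Manifolds are connected, and $\bd\Omega$ is the closure of the reduced boundary of a Caccioppoli set $\Omega$. A compact hypersurface of finite area has \emph{optimal regularity} if it is smooth outside a closed set of Hausdorff dimension at most $n-7$; this set is empty when $n+1\le 7$. A \emph{minimal hypersurface} is always understood to be embedded, locally stable, and of optimal regularity. A \emph{half-volume CMC hypersurface} is a boundary $\bd \Omega$ with $\vol(\Omega)=\frac12\vol(M)$ which either is a minimal hypersurface, or has optimal regularity, is almost-embedded, and has non-zero constant mean curvature with respect to the inward normal. Almost-embedded means that two smooth sheets may touch but not cross.

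\begin{theorem}\label{main}
Let $(M^{n+1},g)$ be a closed Riemannian manifold with $n+1\ge 3$, and let $p\in\N$. There is a half-volume CMC hypersurface $\bd\Omega$ for which one of the following holds.
\begin{itemize}
\item[(i)] The mean curvature of $\bd \Omega$ is non-zero and $\tilde c(p)=\area(\bd\Omega)$.
\item[(ii)] There are disjoint, connected minimal hypersurfaces $\Sigma_i$ and positive integers $\theta_i$ such that $\tilde c(p)=\sum_{i=1}^k\theta_i\area(\Sigma_i)$, and $\bd\Omega$ is the union of the $\Sigma_i$ with $\theta_i$ odd.
\end{itemize}
\end{theorem}

The second alternative requires a minimal hypersurface that encloses exactly half the volume. Excluding this proves the conjecture in its whole range, and in one further dimension.

\begin{theorem}\label{generic}
Let $M^{n+1}$ be a closed manifold with $3\le n+1\le 8$. For a Baire generic smooth metric, alternative {\rm (i)} of Theorem \ref{main} holds for every $p$. In particular, there are infinitely many half-volume CMC hypersurfaces with non-zero mean curvature.
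\end{theorem}

The next theorem needs neither genericity nor a bound on the dimension.

\begin{theorem}\label{infinite}
Let $(M^{n+1},g)$ be a closed Riemannian manifold with $n+1\ge 3$. Assume that either
\begin{itemize}
\item[(a)] $\ric\ge 0$, or
\item[(b)] every minimal hypersurface that encloses half the volume of $M$ is connected and meets all other minimal hypersurfaces.
\end{itemize}
Then $M$ contains infinitely many half-volume CMC hypersurfaces.
\end{theorem}

\noindent Condition (b) holds if $M$ has the Frankel property that any two minimal hypersurfaces intersect. It also holds if no minimal hypersurface encloses half the volume.

All three theorems rest on the following result, which does not involve a volume constraint. The potential $W$ and the constant $\sigma$ are described in Section \ref{spectrum}.

\begin{theorem}\label{one}
Let $(M^{n+1},g)$ be a closed Riemannian manifold with $n+1\ge 3$. Let $\eps_k\to 0$, and let $u_k$ be smooth solutions of
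\[
-\eps_k\lap u_k+\frac{W'(u_k)}{\eps_k}=f_k
\]
with uniformly bounded energy and Morse index. Assume that $f_k\to f$ in $C^2$ and that $f>0$. Then, along a subsequence, $u_k\to \chi_\Omega-\chi_{M\setminus\Omega}$ in $L^1$ and
\[
\frac1{2\sigma}\left(\frac{\eps_k}{2}|\grad u_k|^2+\frac{W(u_k)}{\eps_k}\right)d\vol\rightharpoonup \mathcal H^n\llcorner\bd\Omega.
\]
The boundary $\bd \Omega$ is empty, or is almost-embedded with optimal regularity and mean curvature $f/\sigma$.
\end{theorem}

Bellettini and Wickramasekera \cite{BW} proved that such a limit consists of $\bd\Omega$ together with minimal hypersurfaces of even multiplicity. They left open whether the minimal part can occur, and it is the source of the $\Sigma_i$ in \eqref{old}. The new content of Theorem \ref{one} is that it cannot. Without the index bound it can; see \cite[Section 6.3]{HT}.

The heuristic reason is simple. The forcing pushes two neighboring layers apart. They can collapse only if their mutual attraction balances this pressure, and an attraction of that size is very unstable. The usual way to make such an argument precise is to first write the layers as graphs, as in \cite{WW,CM} and in the recent work \cite{LLW} on the equation without forcing. We avoid this step. We start from the stability inequality of Sternberg and Zumbrun \cite{SZ}, used for limit interfaces by Tonegawa \cite{To2}, but we keep the whole of the non-negative measure that appears in $\lap|\grad u|$. This measure records the attraction between layers. Testing stability with both $|\grad u|$ and $\sqrt{2W(u)}$ shows that the attraction tends to zero, and three integrations by parts then show that the pressure must vanish too.

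Two natural statements remain unproved here. The first is that \emph{every} metric admits infinitely many half-volume CMC hypersurfaces. We cannot exclude that one half-volume minimal hypersurface, together with varying minimal hypersurfaces of even multiplicity, accounts for all large $p$. The second is Theorem \ref{generic} for $n+1\ge 9$. By Theorem \ref{main}, it would suffice to know that generically no singular minimal hypersurface encloses half the volume.

\section{The Phase Transition Half-Volume Spectrum}\label{spectrum}

In this section, we recall the definition of $\tilde c(p)$ and construct the critical points that we need. Fix a smooth, even function $W\colon\R\to[0,\infty)$ such that
\begin{itemize}
\item[(i)] $W(\pm1)=0$ and $W'<0$ on $(0,1)$,
\item[(ii)] $W''(0)<0$,
\item[(iii)] $W''(s)\ge\kappa$ for $|s|\ge\alpha$, where $\kappa>0$ and $\alpha\in(0,1)$.
\end{itemize}
Put $q=\sqrt{2W}$ and $\sigma=\frac12\int_{-1}^1q$. Integrals with no indicated domain or measure are taken over $M$ with respect to volume. The Allen-Cahn energy is
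\[
E_\eps(u)=\int\frac\eps2|\grad u|^2+\frac{W(u)}\eps .
\]
Let $Y$ be the space of functions in $W^{1,2}(M)$ with mean zero. Let $\mathcal G_p$ be the family of compact sets $\mathcal A=-\mathcal A\subset Y\setminus\{0\}$ whose cohomological $\Z_2$-index is at least $p+1$. Following \cite{MZ1}, set
\[
\tilde c(\eps,p)=\frac1{2\sigma}\inf_{\mathcal A\in\mathcal G_p}\sup_{u\in \mathcal A}E_\eps(u),\qquad \tilde c(p)=\liminf_{\eps\to0}\tilde c(\eps,p).
\]
We use three facts from \cite[Section 3]{MZ1}. First, $\mathcal G_p$ is preserved by odd continuous maps into $Y\setminus\{0\}$. Second, if $\mathcal A\in\mathcal G_{p+1}$ and $\ell$ is a continuous linear functional, then $\mathcal A\cap\ker\ell\in\mathcal G_p$. This is proved there for $\ell(u)=\int u$, using only that $\ell$ is odd and continuous. Third, $\tilde c(p)$ is finite and $\tilde c(p)/p^{1/(n+1)}$ has a finite positive limit as $p\to\infty$.

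The proof of \eqref{old} assumes a growth condition on $W$ adapted to low dimensions. The next lemma makes any such condition unnecessary.

\begin{lem}
The number $\tilde c(p)$ depends only on the restriction of $W$ to $[-3,3]$.
\end{lem}

\begin{proof}
Suppose $u\in Y$ and $E_\eps(u)\le\Lambda$. Let $v=\max(-2,\min(u,2))$, and let $\bar v$ be its average. Property (iii) gives $|u-v|\le CW(u)$, so $|\bar v|\le C\eps$, where constants may depend on $\Lambda$. Hence $Tu=v-\bar v$ lies in $Y$ and satisfies $|Tu|\le3$ for small $\eps$. Since $|W'|\le C\sqrt W$ on $[-2,2]$ and $W(v)\le W(u)$,
\[
E_\eps(Tu)\le E_\eps(u)+\frac C\eps\int\left(|\bar v|\sqrt{W(u)}+\bar v^2\right)\le E_\eps(u)+C\sqrt\eps .
\]
In particular $Tu\ne0$, because $E_\eps(0)\to\infty$. The map $T$ is odd and continuous. So $\tilde c(p)$ can be computed using only functions bounded by $3$.
\end{proof}

From now on we assume, as we may, that $W''$ is bounded. We study the equation
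\begin{equation}\label{ac}
-\eps\lap u+\frac{W'(u)}\eps=f.
\end{equation}
To a solution $u$ we associate the bilinear form
\[
Q(a_1,a_2)=\int\eps\grad a_1\cdot\grad a_2+\frac{W''(u)}\eps a_1a_2,
\]
and we write $Q(a)=Q(a,a)$. The \emph{index} of $u$ is the index of $Q$ on $W^{1,2}(M)$. We call $u$ \emph{stable} in an open set if $Q(a)\ge0$ for all $a$ compactly supported there.

For the proof of Theorem \ref{infinite} it is convenient to allow a perturbation of the energy. Let $h\in C^\infty(M)$, let $\tau\ge0$, and let $\psi\colon\R\to[0,1]$ be smooth and even, with $\psi(0)=0$ and $\psi(s)=1$ for $|s|\ge\frac12$. Define
\[
F_{\eps,\tau}(u)=E_\eps(u)+2\sigma\tau\,\psi\Big(\int hu\Big),\qquad c_{\eps,\tau}=\frac1{2\sigma}\inf_{\mathcal A\in\mathcal G_p}\sup_{u\in\mathcal A}F_{\eps,\tau}(u).
\]
The second fact above gives
\begin{equation}\label{between}
\tilde c(\eps,p)\le c_{\eps,\tau}\le\tilde c(\eps,p+1).
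\end{equation}

\begin{prop}\label{exist}
Assume $2\sigma c_{\eps,\tau}<E_\eps(0)$. Then there is a smooth $u\in Y$ with $F_{\eps,\tau}(u)=2\sigma c_{\eps,\tau}$ that has index at most $p+2$ and solves \eqref{ac} with
\[
f=\lambda-2\sigma\tau\,\psi'\Big(\int hu\Big)h
\]
for some $\lambda\in\R$.
\end{prop}

\begin{proof}
The functional $F_{\eps,\tau}|_Y$ is even and $C^2$, and it is coercive by the Poincar\'e inequality. With respect to the inner product $\eps\int\grad a_1\cdot\grad a_2$, its gradient is the identity plus a compact map. So it satisfies the Palais-Smale condition and has Fredholm Hessians. For such a functional, the min-max value over $\mathcal G_p$, when it lies below the value at $0$, is attained at a critical point of Morse index at most $p$; see \cite[Chapter 10]{Gh}, and compare \cite[Theorem 3.3]{GG}. The equation is the Lagrange multiplier rule, and smoothness follows from elliptic regularity. Finally, $Q$ agrees with the Hessian of $F_{\eps,\tau}$ on the subspace $\{\int a=\int ha=0\}$, which has codimension at most two.
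\end{proof}

The next proposition is a version of an estimate of Chen \cite{XC}; see also the appendix of \cite{MZ1}.

\begin{prop}\label{mult}
Let $\eps_k\to0$, and let $u_k\in Y$ solve \eqref{ac} with $f_k=\lambda_k+\tilde f_k$, where $\lambda_k\in\R$. If $E_{\eps_k}(u_k)$ and $\|\tilde f_k\|_{C^1}$ are bounded, then $\lambda_k$ is bounded.
\end{prop}

\begin{proof}
Suppose $|\lambda_k|\to\infty$ along a subsequence. The energy bound shows that $u_k$ is bounded in $L^2$ and that $\int_0^{u_k}q(s)\,ds$ is bounded in $W^{1,1}$. Thus we may assume $u_k\to u_\infty$ in $L^1$, with $|u_\infty|=1$ and $\int u_\infty=0$. As $u_\infty$ is not constant, there is a smooth vector field $X$ with $\int u_\infty\dv X\ne0$. Multiplying \eqref{ac} by $X\cdot\grad u_k$ gives
\[
\int u_k\dv(f_kX)=\int\left(\frac{\eps_k}2|\grad u_k|^2+\frac{W(u_k)}{\eps_k}\right)\dv X-\eps_k\grad X(\grad u_k,\grad u_k).
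\]
The right side is bounded, and hence so is $\lambda_k\int u_k\dv X$. This is a contradiction.
\end{proof}

\section{Limit Interfaces with Non-Zero Forcing}\label{limit}

In this section, we prove Theorem \ref{one}.

\begin{defn}
A sequence of smooth solutions $u_k$ of \eqref{ac}, with parameters $\eps_k\to0$ and right sides $f_k$, is \emph{admissible} if the energies and indices are bounded and $f_k$ converges in $C^2$. We denote the limit of $f_k$ by $f$.
\end{defn}

Fix an admissible sequence. We usually drop the subscript $k$ from $u_k$ and $\eps_k$, and we write $q$ for $q(u)$. The letter $C$ denotes constants independent of $k$. Put $r=|\grad u|$. Where $r>0$, let $\nu=\grad u/r$, let $A=\grad\nu|_{\nu^\perp}$ be the second fundamental form of the level sets, and let $H=\dv\nu$ be its trace. Where $r=0$, set $\nu$, $A$, and $H$ equal to zero. The maximum principle, and Schauder estimates on balls of radius $\eps$, give
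\begin{equation}\label{sup}
|u|\le1+C\eps,\qquad \eps r+\eps^2|\grad^2u|\le C.
\end{equation}
Define varifolds $V_k$ by
\[
V_k(\varphi)=\frac1{2\sigma}\int_{\{r>0\}}\varphi(x,\nu^\perp)\,qr.
\]
By the coarea formula, $V_k$ is an average of the level sets $\{u=s\}$ with weight $q(s)$. We need two known theorems.

\begin{theorem}[Hutchinson-Tonegawa \cite{HT}, Tonegawa \cite{To1}; see \cite{Gua,BW} for manifolds]\label{ht}
Along a subsequence, $u_k\to\chi_\Omega-\chi_{M\setminus\Omega}$ in $L^1$ for a Caccioppoli set $\Omega$, the varifolds $V_k$ converge to an integral varifold $V$, and
\begin{equation}\label{equi}
\int\left|\eps r^2-\frac{q^2}\eps\right|\to0 .
\end{equation}
The density of $V$ is odd almost everywhere on the reduced boundary of $\Omega$, and even almost everywhere else. If $f=0$, then $V$ is stationary.
\end{theorem}

\begin{theorem}[Bellettini-Wickramasekera {\cite[Theorem 4.1]{BW}}]\label{bw}
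If $f>0$, then $V=|\bd\Omega|+V_0$. The boundary $\bd\Omega$ is empty, or is almost-embedded with optimal regularity and mean curvature $f/\sigma$ with respect to the inward normal. The varifold $V_0$ is zero, or is an embedded hypersurface of optimal regularity with zero mean curvature and locally constant even multiplicity. Moreover, $\mathcal H^n(\bd\Omega\cap\spt\|V_0\|)=0$.
\end{theorem}

We pass to the subsequence of Theorem \ref{ht}. Since $(q-\eps r)^2\le|q^2-\eps^2r^2|$, equation \eqref{equi} gives
\begin{equation}\label{equi2}
\frac1\eps\int(q-\eps r)^2\to0.
\end{equation}
Thus the weight $qr$ in the definition of $V_k$ can be replaced by $\eps r^2$ or by $q^2/\eps$ without changing the limit. In particular, the normalized energy measures converge to $\|V\|$. Note also that $\int q\le C\sqrt\eps$.

After passing to a further subsequence, there is a finite set $P$ such that every point outside $P$ has a neighborhood in which $u_k$ is stable for all large $k$. Indeed, let $\rho_k(x)$ be the supremum of the radii $\rho\le1$ such that $u_k$ is stable in $B_\rho(x)$. These functions are $1$-Lipschitz, so a subsequence converges uniformly. By the index bound, the limit has finitely many zeros.

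The first lemma introduces the measure that records the attraction between layers.

\begin{lem}\label{bochner}
There is a measure $\m\ge\eps r|A|^2\,d\vol$ such that every Lipschitz function $a$ satisfies
\begin{equation}\label{m}
Q(r,a)=-\int a\,d\m+\int ab,\qquad b=\grad f_k\cdot\nu-\eps r\ric(\nu,\nu).
\end{equation}
Moreover, $|b|\le C$ and $\int r\le C$.
\end{lem}

\begin{proof}
Let $r_\delta=\sqrt{r^2+\delta^2}$. Bochner's formula and \eqref{ac} give
\[
\eps\lap r_\delta=\eps\,\frac{|\grad^2u|^2-|\grad r_\delta|^2}{r_\delta}+\frac r{r_\delta}\left(\frac{W''(u)}\eps r-b\right).
\]
The first term on the right is non-negative, and its integral is bounded as $\delta\to0$. It therefore converges weakly to a measure $\m$, and \eqref{m} follows. Where $r>0$ we have $|\grad^2u|^2-|\grad r|^2\ge r^2|A|^2$, which gives the lower bound for $\m$. The bound on $b$ follows from \eqref{sup}. Taking $a=1$ in \eqref{m} gives $\int W''(u)r\le C\eps$, and so
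\[
\kappa\int_{\{|u|\ge\alpha\}}r\le C\eps+C\int_{\{|u|<\alpha\}}r.
\]
The last integral is at most $C\int qr\le CE_\eps(u)$.
\end{proof}

For smooth $\phi$ and Lipschitz $a$, expanding the gradients gives
\begin{equation}\label{product}
Q(\phi r,\phi a)=Q(r,\phi^2a)+\eps\int\left(ra|\grad\phi|^2+\phi r\grad a\cdot\grad\phi-\phi a\grad r\cdot\grad\phi\right).
\end{equation}
Taking $a=r$ and using Lemma \ref{bochner}, we find that
\begin{equation}\label{stab}
Q(\phi r)+\int\phi^2r\,d\m=\int\eps r^2|\grad\phi|^2+\int\phi^2rb\le C .
\end{equation}
If $\phi$ is supported in an open set where $u$ is stable, then both terms on the left are non-negative. In that case
\begin{equation}\label{L2}
Q(\phi r)\le C,\qquad\int\phi^2\eps r^2|A|^2\le C.
\end{equation}

Until the end of the proof of Proposition \ref{key}, we work in the following setting. Let $\Sigma$ be a smooth embedded piece of hypersurface with zero mean curvature, and let $U$ be a tubular neighborhood of $\Sigma$. \emph{Assume that in $U$ the varifold $V$ is $\Sigma$ with locally constant positive multiplicity, and that $u_k$ is stable in $U$.} Let $N$ be the gradient of the signed distance to $\Sigma$. If $\Sigma$ is one-sided, $N$ is defined up to sign, which will not matter.

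We call $\phi\in C_c^\infty(U)$ \emph{adapted} if $\grad\phi\cdot N=0$ along $\Sigma$. Products of cutoff functions in Fermi coordinates are adapted. For adapted $\phi$, varifold convergence gives
\begin{equation}\label{adapted}
\int\left(\eps r^2+\frac{q^2}\eps\right)|\nu\cdot\grad\phi|\to0 .
\end{equation}

\begin{lem}\label{curv}
Let $\phi\in C_c^\infty(U)$, and let $\gamma\colon\R\to\R$ be bounded and continuous. Then
\begin{gather}
\int\phi^2|q-\eps r|\,r|H|\to0,\label{c0}\\
\int\phi^2\gamma(u)\,qrH\to0,\qquad\int\phi^2\gamma(u)\,\eps r^2H\to0,\label{c1}\\
2\sigma\int\phi^2|A_\Sigma|^2\,d\|V\|\le\liminf_{k\to\infty}\int\phi^2\eps r^2|A|^2.\label{c2}
\end{gather}
\end{lem}

\begin{proof}
The Cauchy-Schwarz inequality, \eqref{equi2}, and \eqref{L2} give \eqref{c0}.

Put $\eta=\nu\cdot N$ and $\theta=\sqrt{1-\eta^2}$. As a function on the Grassmann bundle, $\theta$ is continuous and vanishes on the tangent planes of $\Sigma$. Hence $\int|\phi|\theta\,qr\to0$, and
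\begin{equation}\label{tilt}
\int\phi^2\theta|A|\,qr\le\left(\int\phi^2\eps r^2|A|^2\right)^{1/2}\left(\int_{\{r>0\}}\phi^2\theta^2\frac{q^2}\eps\right)^{1/2}\to0 .
\end{equation}
Let $T$ be either of the symmetric tensors $\eta g$ and $\grad N$, and let $\langle\cdot,\cdot\rangle_\nu$ be the inner product of tensors restricted to $\nu^\perp$. On a regular level set $\Gamma$ of $u$, the tangent field $N^\top=N-\eta\nu$ has length $\theta$, and its covariant derivative is the restriction of $\grad N-\eta A$. The restriction of $T$ to $\Gamma$ has covariant derivative at most $C(1+|A|)$ on $\spt \phi$. The divergence theorem on $\Gamma$, applied to $\phi^2T(\cdot,N^\top)$, therefore gives
\[
\left|\int_\Gamma\phi^2\langle\eta A-\grad N,T\rangle_\nu\right|\le C\int_\Gamma|\phi|\theta+\phi^2\theta|A|.
\]
Multiply by $|\gamma(s)|q(s)$ and integrate over the levels $s$. By Sard's theorem, the coarea formula, and \eqref{tilt},
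\begin{equation}\label{T}
\int_{\{r>0\}}\phi^2\gamma(u)\langle\eta A-\grad N,T\rangle_\nu\,qr\to0 .
\end{equation}

First take $T=\eta g$. Then $\langle\eta A-\grad N,T\rangle_\nu=H-\theta^2H-\eta\dv_{\nu^\perp}N$. The second term is negligible by \eqref{tilt}. The third is negligible by varifold convergence, because $\dv_\Sigma N=0$. This proves the first limit in \eqref{c1}, and the second follows from \eqref{c0}.

Next take $T=\grad N$ and $\gamma=1$. Then \eqref{T} says that
\[
\int\phi^2\eta\langle A,\grad N\rangle_\nu\,qr\to2\sigma\int\phi^2|A_\Sigma|^2\,d\|V\|.
\]
The square of the left side is at most $\int\phi^2\eps r^2|A|^2$ times $\int\phi^2|\grad N|^2q^2/\eps$. The latter integral also tends to $2\sigma\int\phi^2|A_\Sigma|^2\,d\|V\|$, and \eqref{c2} follows.
\end{proof}

Inequality \eqref{stab} controls $\m$ with the weight $r$, which vanishes between two layers. The next lemma is the main estimate. It controls $\m$ with the weight $q$, which does not vanish there.

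\begin{lem}\label{force}
If $\phi$ is adapted, then $\int\phi^2q\,d\m\to0$.
\end{lem}

\begin{proof}
We first show that $Q(\phi q)\to0$. The wells of $W$ are non-degenerate, so there is a smooth function $\bar q\colon\R\to\R$ with $|\bar q|=q$. Using $W'=\bar q\bar q'$, $W''=(\bar q')^2+\bar q\bar q''$, and \eqref{ac}, we compute
\[
-\eps\lap\big(\bar q(u)\big)+\frac{W''(u)}\eps\bar q(u)=\bar q''(u)\left(\frac{q^2}\eps-\eps r^2\right)+f_k\,\bar q'(u).
\]
Hence, by \eqref{equi},
\[
Q(\phi q)=Q(\phi\bar q(u))\le\eps\int q^2|\grad\phi|^2+C\int\left|\frac{q^2}\eps-\eps r^2\right|+C\int q\to0 .
\]
By stability, $Q$ is positive semi-definite on functions supported in $U$. So \eqref{L2} gives
\[
|Q(\phi r,\phi q)|\le Q(\phi r)^{1/2}\,Q(\phi q)^{1/2}\to0 .
\]
Now take $a=q$ in \eqref{product} and integrate the last term by parts. This gives
\[
Q(\phi r,\phi q)-Q(r,\phi^2q)=\eps\int2\phi r\,\grad q\cdot\grad\phi+rq\left(2|\grad\phi|^2+\phi\lap\phi\right).
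\]
Since $|\grad q\cdot\grad\phi|\le Cr|\nu\cdot\grad\phi|$, the right side tends to zero by \eqref{adapted}. Thus $Q(r,\phi^2q)\to0$. The lemma follows from \eqref{m}, because $\int q|b|\to0$.
\end{proof}

As a first consequence, the gradient of $u$ is rarely small inside a layer.

\begin{lem}\label{bad}
Let $\phi\in C_c^\infty(U)$ and $s_0\in(0,1)$. For all sufficiently small $c>0$, the set
\[
Z=\{x\in\spt\phi:\ |u|\le s_0,\ \eps r\le2c\}
\]
satisfies $\vol(Z)=o(\eps^2)$.
\end{lem}

\begin{proof}
We claim that, if $c$ is small enough and $k$ is large, then
\begin{equation}\label{ball}
\int_{B_\eps(x)}q\,d\m\ge c\,\eps^{n-1}\qquad\text{for all }x\in Z .
\end{equation}
Otherwise, along a subsequence there are points $x_k\in\spt\phi$ with $|u(x_k)|\le s_0$, $\eps r(x_k)\to0$, and $\eps^{1-n}\int_{B_\eps(x_k)}q\,d\m\to0$. Rescale by $\eps^{-1}$ about $x_k$. A subsequence converges in $C^2_{\rm loc}$ to a stable solution $v$ of $\lap v=W'(v)$ on $\R^{n+1}$, with $|v(0)|\le s_0$ and $\grad v(0)=0$.

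Under this rescaling of \eqref{m}, the mass of $\m$ is multiplied by $\eps^{1-n}$ and $b$ is multiplied by $\eps^2$. Since $q(v)>0$ near the origin, we obtain $\lap|\grad v|=W''(v)|\grad v|$ there in the sense of distributions. The strong maximum principle gives $\grad v=0$ near the origin. So $W'(v(0))=0$, and hence $v=0$ near the origin. By unique continuation $v\equiv0$. This solution is unstable because $W''(0)<0$, and the claim is proved.

Choose a maximal $2\eps$-separated subset of $Z$. Apply Lemma \ref{force} to an adapted function that equals $1$ near $\spt\phi$. By \eqref{ball}, the subset has $o(\eps^{1-n})$ points. The balls of radius $2\eps$ about these points cover $Z$.
\end{proof}

\begin{lem}\label{core}
If $\phi$ is adapted and $K\in C_c^\infty(-1,1)$, then
\[
\frac1\eps\int\phi^2K'(u)\,r\to0 .
\]
\end{lem}

\begin{proof}
Choose $s_0<1$ with $\spt K\subset[-s_0,s_0]$. Take $c$ and $Z$ as in Lemma \ref{bad}, with $q\ge4c$ on $[-s_0,s_0]$. Let $\beta\colon \R\to[0,1]$ be smooth, with $\beta=0$ on $(-\infty,c]$ and $\beta=1$ on $[2c,\infty)$. Below, $\beta$ and $\beta'$ are evaluated at $\eps r$, and $K$ and $K'$ at $u$. The divergence theorem for the smooth vector field $\phi^2K\beta\nu$ gives
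\[
\frac1\eps\int\phi^2K'r=\frac1\eps\int\phi^2\left[(1-\beta)K'r-\eps K\beta'\,\nu\cdot\grad r\right]-\frac1\eps\int K\beta\,\nu\cdot\grad\phi^2-\frac1\eps\int\phi^2K\beta H .
\]
The first integrand on the right is supported in $Z$ and is bounded by $C/\eps$, by \eqref{sup}. So the first term is at most $C\vol(Z)/\eps^2$, which tends to zero. The second term tends to zero by \eqref{adapted}, since $|K|\le Cq^2$.

For the third term, let $\gamma=K/q^2\in C_c^\infty(-1,1)$. Where $r>0$ and $|u|\le s_0$, we have
\[
\left|\frac{K\beta}\eps-\gamma(u)\,qr\right|\le Cr\left|\frac{q\beta}{\eps r}-1\right|\le Cr\,|q-\eps r| .
\]
The last inequality is clear when $\eps r\ge2c$. When $\eps r<2c$ it holds because $\beta/(\eps r)\le1/c$ and $q-\eps r\ge2c$. Hence the third term tends to zero by \eqref{c0} and \eqref{c1}.
\end{proof}

\begin{prop}\label{key}
In the setting above, $f$ vanishes on $\Sigma$.
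\end{prop}

\begin{proof}
Suppose not. After replacing $u$ by $-u$ if necessary, there are an adapted $\phi$ and a constant $c_0>0$ such that $\|V\|(\phi^2)>0$ and $f_k\ge c_0$ on $\spt\phi$ for large $k$.

Since $\lap u=\nu\cdot\grad r+rH$ where $r>0$, equation \eqref{ac} gives
\begin{equation}\label{point}
\eps\grad r\cdot\grad u=r\left(\frac{W'(u)}\eps-f_k\right)-\eps r^2H
\end{equation}
almost everywhere. Hence $\dv(\eps r\grad u)=2r(W'(u)/\eps-f_k)-\eps r^2H$. Multiply by $\phi^2$ and integrate. By \eqref{adapted} and \eqref{c1},
\begin{equation}\label{first}
\int\phi^2r\left(\frac{W'(u)}\eps-f_k\right)\to0 .
\end{equation}

The function $W/W'$ extends smoothly across $s=1$, with value $0$ and derivative $\frac12$ there. Fix a small $\delta>0$ such that $(W/W')'\le\frac34$ on $[1-2\delta,1+2\delta]$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $[0,1-2\delta]$ and $\chi=1$ on $[1-\delta,\infty)$. Let $\zeta$ be the odd function that equals $\chi W/W'$ on $[0,\infty)$. Since $W/W'<0$ on $(0,1)$, for large $k$ we have
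\[
\zeta'(u)\le\tfrac34,\qquad|\zeta(u)|\le Cq .
\]
Moreover, $K=W-\zeta W'$ belongs to $C_c^\infty(-1,1)$.

By \eqref{m} and Lemma \ref{force}, we have $Q(r,\phi^2\zeta(u))\to0$. On the other hand, \eqref{point} and an integration by parts give
\begin{align*}
Q(r,\phi^2\zeta(u))={}&\int\phi^2r\left(\frac{(\zeta W')'(u)}\eps-\zeta'(u)f_k\right)-\int\phi^2\zeta'(u)\,\eps r^2H\\
&-\eps\int r\left(\zeta'(u)\grad u\cdot\grad\phi^2+\zeta(u)\lap\phi^2\right).
\end{align*}
The last two integrals tend to zero by \eqref{c1}, \eqref{adapted}, and the bound $\int r\le C$. Therefore
\begin{equation}\label{second}
\int\phi^2r\left(\frac{(\zeta W')'(u)}\eps-\zeta'(u)f_k\right)\to0 .
\end{equation}
Subtracting \eqref{second} from \eqref{first} and applying Lemma \ref{core}, we obtain
\[
\int\phi^2r\,\big(1-\zeta'(u)\big)f_k=\frac1\eps\int\phi^2K'(u)\,r+o(1)\to0 .
\]
The left side is at least $\frac{c_0}4\int\phi^2r$, so $\int\phi^2r\to0$. But $q(u)$ is bounded and $\int\phi^2qr\to2\sigma\|V\|(\phi^2)>0$. This is a contradiction.
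\end{proof}

We are now ready to prove the multiplicity one theorem.

\begin{proof}[Proof of Theorem \ref{one}]
By Theorem \ref{bw}, it suffices to show that $V_0=0$. If not, then $V_0$ has a regular point outside $\bd\Omega\cup P$. A small neighborhood of this point is a set $U$ as above. Proposition \ref{key} shows that $f$ vanishes at the point, contrary to hypothesis.
\end{proof}

\section{Hypersurfaces Associated to the Half-Volume Spectrum}

In this section, we prove Theorems \ref{main}, \ref{generic}, and \ref{infinite}. The Lagrange multiplier may tend to zero, and Theorem \ref{bw} does not cover that case. We use the following proposition, which is due to Tonegawa and Wickramasekera \cite{TW} and Guaraco \cite{Gua} when every $f_k$ is identically zero. A proof along their lines is given in the appendix.

\begin{prop}\label{zero}
If an admissible sequence has $f=0$, then $V=\sum_{i=1}^k\theta_i|\Sigma_i|$, where the $\theta_i$ are positive integers and the $\Sigma_i$ are disjoint minimal hypersurfaces with connected regular parts.
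\end{prop}

\begin{prop}\label{dichotomy}
Let $u_k\in Y$ be an admissible sequence for which $f$ is constant, and let $\Omega$ and $V$ be as in Theorem \ref{ht}. Then $\bd\Omega$ is a half-volume CMC hypersurface. If $f\ne0$, then its mean curvature is non-zero and $V=|\bd\Omega|$. If $f=0$, then $V$ is as in Proposition \ref{zero}, and $\bd\Omega$ is the union of the $\Sigma_i$ with $\theta_i$ odd.
\end{prop}

\begin{proof}
Since $\int u_k=0$, the set $\Omega$ has half the volume of $M$. If $f\ne0$, apply Theorem \ref{one} to $u_k$ or $-u_k$. If $f=0$, combine Proposition \ref{zero} with the parity statement in Theorem \ref{ht}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\eps_k\to0$ with $\tilde c(\eps_k,p)\to\tilde c(p)$. Since $E_{\eps_k}(0)\to\infty$, Proposition \ref{exist} applies with $\tau=0$ and gives solutions $u_k\in Y$. By Proposition \ref{mult}, a subsequence is admissible and has constant $f$. Its limit satisfies $\|V\|(M)=\tilde c(p)$, and Proposition \ref{dichotomy} gives the result.
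\end{proof}

Next we turn to generic metrics. The following fact was obtained in low dimensions in \cite[Appendix B]{MZ2}. We include a short proof that works in any dimension.

\begin{prop}\label{meager}
The metrics for which some smooth, embedded minimal hypersurface encloses half the volume of $M$ form a meager set.
\end{prop}

\begin{proof}
Let $\mathcal N_j$ be the set of metrics admitting such a hypersurface with normal injectivity radius at least $1/j$. This condition bounds the curvature and the area, and it gives smooth compactness with multiplicity one. So $\mathcal N_j$ is closed, and we must show that it has empty interior.

By White's theorem \cite{Wh}, the metrics for which all smooth closed minimal hypersurfaces are non-degenerate are dense. Let $g$ be such a metric. It has only finitely many hypersurfaces of the kind that defines $\mathcal N_j$. Choose a ball disjoint from all of them, and a non-zero function $\varphi\ge0$ supported in this ball. Suppose that $g_i=e^{t_i\varphi}g$ lies in $\mathcal N_j$ for a sequence $t_i\downarrow0$, with corresponding hypersurfaces $\bd\Omega_i$. A subsequence converges smoothly to one of the finitely many hypersurfaces, say $\bd\Omega$. For large $i$, the hypersurface $\bd\Omega_i$ misses $\spt\varphi$ and so is minimal for $g$. By non-degeneracy it equals $\bd\Omega$. But the ball lies on one side of $\bd\Omega$, so $\bd\Omega$ cannot enclose half the volume for both $g$ and $g_i$. Thus $g$ is not an interior point of $\mathcal N_j$.
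\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For $n+1\le7$, all minimal hypersurfaces are smooth. For $n+1=8$, Li and Wang \cite{LW} proved that, for a generic smooth metric, every embedded, locally stable minimal hypersurface is smooth. In either case, Proposition \ref{meager} excludes alternative (ii) of Theorem \ref{main} for a generic metric. Since $\tilde c(p)\to\infty$, infinitely many distinct hypersurfaces occur.
\end{proof}

To treat non-negative Ricci curvature, we need the rigid case of Frankel's theorem \cite{Fr,Ka}. We indicate why singularities do not affect it.

\begin{lem}\label{frankel}
Assume $\ric\ge0$. If $\Sigma_1$ and $\Sigma_2$ are disjoint minimal hypersurfaces with connected regular parts, then $\area(\Sigma_2)/\area(\Sigma_1)\in\{\frac12,1,2\}$.
\end{lem}

\begin{proof}
Let $d_i$ be the distance to $\Sigma_i$. A point of $\Sigma_i$ that is nearest to some point outside $\Sigma_i$ is regular. Indeed, a tangent cone there lies in a half-space, so it is a hyperplane, and the regularity theorem of Schoen and Simon \cite{SS} applies. The usual comparison theorem therefore shows that $d_i$ is superharmonic on $M\setminus\Sigma_i$ in the barrier sense.

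Take a shortest geodesic from $\Sigma_1$ to $\Sigma_2$, of length $\ell$. Let $D$ be the component of $M\setminus(\Sigma_1\cup\Sigma_2)$ containing its interior. The function $d_1+d_2$ attains its minimum $\ell$ in $D$, so it is constant there. Thus $d_1$ is harmonic in $D$, and Bochner's formula gives $\grad^2d_1=0$. It follows that $D$ is isometric to $S\times(0,\ell)$, where $S$ is closed and connected. Following the geodesics $\{x\}\times(0,\ell)$ to their ends gives a local isometry from $S$ to the regular part of each $\Sigma_i$. This is a covering map. It has degree one or two, because each point of $\Sigma_i$ has only two unit normals.
\end{proof}

The last proof follows the counting scheme of Marques and Neves \cite{MN}. Their Lusternik-Schnirelmann step is carried out here by means of the functionals $F_{\eps,\tau}$.

\begin{proof}[Proof of Theorem \ref{infinite}]
Suppose that $\bd\Omega_1,\dots,\bd\Omega_J$ are the only half-volume CMC hypersurfaces. Let $\mathcal S$ be the set of masses $\|V\|(M)$ that arise in Proposition \ref{dichotomy}.

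We claim that $\mathcal S$ lies in finitely many sets of the form $a\N$ with $a>0$. If $f\ne0$, the mass is the area of some $\bd\Omega_j$. If $f=0$ and (b) holds, then $V$ is an integer multiple of some $|\bd\Omega_j|$. If $f=0$ and (a) holds, then Lemma \ref{frankel} shows that the mass is an integer multiple of half the area of a component of some minimal $\bd\Omega_j$. This proves the claim.

The numbers $\tilde c(p)$ are non-decreasing, belong to $\mathcal S$, and grow like $p^{1/(n+1)}$. By the claim they cannot all be distinct. So there is a $p$ with $\tilde c(p)=\tilde c(p+1)$; call this value $L$. Choose $\eps_k\to0$ with $\tilde c(\eps_k,p+1)\to L$.

Choose a ball disjoint from every $\bd\Omega_j$, and a smooth function $h\ge0$ supported in it with $\int h=1$. Then
\begin{equation}\label{separate}
\left|\int h\,(\chi_{\Omega_j}-\chi_{M\setminus\Omega_j})\right|=1\qquad\text{for all }j .
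\end{equation}
By \eqref{between}, we have $c_{\eps_k,\tau}\to L$ for each $\tau>0$. Let $u_{k,\tau}$ be the solutions given by Proposition \ref{exist}.

Fix $\tau>0$ so small that $L-\tau\notin\mathcal S$. Suppose that $|\int hu_{k,\tau}|\ge\frac12$ for infinitely many $k$. For these $k$ we have $\psi=1$ and $\psi'=0$ at $\int hu_{k,\tau}$. So the right side of \eqref{ac} is constant, and $E_{\eps_k}(u_{k,\tau})\to2\sigma(L-\tau)$. By Proposition \ref{mult} a subsequence is admissible, and hence $L-\tau\in\mathcal S$. This is false. Therefore $|\int hu_{k,\tau}|<\frac12$ for all large $k$.

We can thus choose $\tau_i\to0$ and $k_i\to\infty$ such that the solutions $u_i=u_{k_i,\tau_i}$ have bounded energy and satisfy $|\int hu_i|<\frac12$. The non-constant part of the right side of \eqref{ac} tends to zero smoothly. By Proposition \ref{mult}, a subsequence is admissible and has constant $f$. Proposition \ref{dichotomy} gives a half-volume CMC hypersurface $\bd\Omega$ with $|\int h\,(\chi_\Omega-\chi_{M\setminus\Omega})|\le\frac12$. This contradicts \eqref{separate}.
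\end{proof}

\section{Appendix}

This appendix contains the proof of Proposition \ref{zero}. We keep the notation of Section \ref{limit} and assume $f=0$, so that $V$ is a stationary integral varifold. Let $\reg V$ be the set where $\spt\|V\|$ is a smooth embedded hypersurface. A \emph{classical singularity} is a point near which $\spt\|V\|$ consists of three or more embedded $C^{1,\alpha}$ hypersurfaces with boundary that meet only along their common boundary.

Wickramasekera \cite[Theorem 18.1]{Wi} proved that a stationary integral $n$-varifold in a ball of $M$ has optimal regularity if its regular part is stable and it has no classical singularities. We check these two hypotheses.

\begin{lem}\label{a1}
Every point of $M$ has a neighborhood in which $\reg V$ is stable.
\end{lem}

\begin{proof}
Let $O$ be an open set in which a subsequence of $u_k$ is stable. Extend a given $\phi\in C_c^\infty(O\cap\reg V)$ to an adapted function on a thin tubular neighborhood. Since $\grad f_k\to0$ and $\int r\le C$, equation \eqref{stab} gives
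\[
\int\phi^2\eps r^2|A|^2\le\int\eps r^2\left(|\grad\phi|^2-\ric(\nu,\nu)\phi^2\right)+o(1).
\]
By \eqref{c2}, the stability inequality for $\reg V$ holds in $O$.

Let $I$ be a bound for the indices of the $u_k$. We have shown that $\reg V$ is stable in at least one of any $I+1$ disjoint open sets. If it were unstable in every punctured ball about a point, then it would be unstable in $I+1$ disjoint annuli. So it is stable in some punctured ball. Points have zero capacity because $n\ge2$, and therefore it is stable in the whole ball.
\end{proof}

\begin{lem}\label{a2}
The varifold $V$ has no classical singularities.
\end{lem}

\begin{proof}
Suppose it has one. The common boundary has dimension $n-1\ge1$, so it meets a ball in which $u_k$ is stable for large $k$. By \eqref{L2}, a subsequence of the measures $\eps r^2|A|^2\,d\vol$ converges in this ball to a Radon measure $\mu$. For $\mathcal H^{n-1}$-almost every point $y$ we have $\mu(B_\rho(y))=O(\rho^{n-1})$ as $\rho\to 0$. Fix such a point on the common boundary. By the Cauchy-Schwarz inequality and the monotonicity formula for $V$,
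\[
\limsup_{k\to\infty}\rho^{1-n}\int_{B_\rho(y)}|A|\,qr=O(\rho^{1/2}).
\]
By the Hopf lemma, the tangent cone to $V$ at $y$ consists of three or more distinct half-hyperplanes with a common edge.

Write $\R^{n+1}=\R^2\times\R^{n-1}$, with coordinates $(x,z)$ and with edge $\{x=0\}$. Rescale in normal coordinates at $y$ and take a diagonal sequence. We obtain smooth functions $v=v_k$ whose associated varifolds converge to the tangent cone, and which satisfy
\[
\int_{D\times D'}|A|\,q(v)|\grad v|\to0 .
\]
Here $D\subset\R^2$ and $D'\subset\R^{n-1}$ are the balls of radius $3$ about the origin, and $A$ and $\nu$ now refer to the level sets of $v$ in the Euclidean metric.

Two of the half-hyperplanes have the form $\R_+a_j\times\R^{n-1}$, where $a_1\ne\pm a_2$ are unit vectors in $\R^2$. Let $e_j\in\R^2$ be a unit vector orthogonal to $a_j$, and fix $\delta>0$ small compared to the angle between the lines $\R a_1$ and $\R a_2$. Choose a smooth function $\chi_j(x,\nu)$ on $\R^2\times S^n$ which is odd in $\nu$ and is supported where $|x-a_j|<\delta$ and $|\nu\mp e_j|<\delta$. Require that $\chi_j\,\nu\cdot e_j\ge0$ and $\chi_j(a_j,e_j)>0$. Define
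\[
G_j(z)=\int_D\chi_j(x,\nu)\,(\nu\cdot e_j)\,q(v)|\grad v|\,dx .
\]
By varifold convergence, $G_j$ converges weakly on $D'$ to a constant $c_j>0$.

This convergence is strong. Indeed, the vector field $X=(\nu\cdot e_j)\,\bd_{z_i}-(\nu\cdot\bd_{z_i})\,e_j$ is tangent to each regular level set and is divergence free on it. It satisfies $|X\chi_j|\le C(|A|+|\nu\cdot\bd_{z_i}|)$. For $\xi\in C_c^\infty(D')$, integrate $X(\chi_j\xi)$ over the level sets and use the coarea formula. This gives
\[
\left|\int_{D'}G_j\,\bd_{z_i}\xi\right|\le C\|\xi\|_{L^\infty}\int_{D\times D'}\big(|A|+|\nu\cdot\bd_{z_i}|\big)\,q(v)|\grad v| .
\]
The last integral tends to zero, so the total variation of $G_j$ does too. By the Poincar\'e inequality, $G_j\to c_j$ in $L^1(D')$. We can therefore choose $z=z_k$ such that
\[
G_1(z)\ge\frac{c_1}2,\qquad G_2(z)\ge\frac{c_2}2,\qquad R:=\int_{D\times\{z\}}|A|\,q(v)|\grad v|\,dx\to0 .
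\]

For almost every $s$, the level set $\Gamma_s=\{x\in D:v(x,z)=s\}$ is a smooth curve. Along it, $\nu$ changes at rate at most $|A|$. The coarea formula in $D$ gives
\[
G_j(z)\le C\int q(s)\,\mathcal H^1(\Gamma_s\cap\{\chi_j\ne0\})\,ds,\qquad\int q(s)\int_{\Gamma_s}|A|\,d\mathcal H^1\,ds\le R .
\]
Consider the maximal arcs of the curves $\Gamma_s$ on which $|\nu\mp e_j|<2\delta$ and which meet $\{\chi_j\ne0\}$. Each is a graph of slope $O(\delta)$ over the line $\R a_j$, so it has bounded length. If it has an endpoint inside $D$, then the integral of $|A|$ along it is at least $\delta$. If this were true of every arc, we would get $G_j(z)\le CR/\delta$, which fails for large $k$.

So for each $j$ some arc runs all the way across $D$, within distance $O(\delta)$ of the line $\R a_j$. These two arcs must intersect. At a common point, $\nu$ is within $2\delta$ of both $\pm e_1$ and $\pm e_2$. This is impossible for small $\delta$.
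\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
By Lemmas \ref{a1} and \ref{a2} and Wickramasekera's theorem, $\spt\|V\|$ is embedded, locally stable, and of optimal regularity. The multiplicity is constant on each component of $\reg V$, by the constancy theorem. The closures of these components are minimal hypersurfaces, and there are finitely many of them by the monotonicity formula. Two of them can meet only in the singular set, which has zero $\mathcal H^{n-2}$ measure. Ilmanen's maximum principle \cite[Theorem A]{Il} says that minimal hypersurfaces whose intersection is this small are disjoint.
\end{proof}

\end{document}
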